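\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\Inc}{Inc}
\DeclareMathOperator{\se}{se}
\DeclareMathOperator{\shad}{shad}
\DeclareMathOperator{\Top}{top}
\DeclareMathOperator{\Mid}{Mid}
\DeclareMathOperator{\gap}{gap}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\anc}{\sqsubseteq}
\setlist[enumerate,1]{label=\textup{(\roman*)},noitemsep}

\title{Linear bounds on the dimension of posets with planar cover graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Blake, Hodor, Micek, Seweryn, and Trotter showed that a poset $P$ with a planar
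cover graph has dimension $\Oh(\se(P)^8)$, where $\se(P)$ is the largest order of
a standard example in $P$. We prove that $\dim(P)\le 2888\se(P)+12$. As
$\dim(P)\ge\se(P)$, this is optimal up to the constant. We deduce that the
dimension of a poset with a planar cover graph is at most linear in its height,
and that posets with $k$-outerplanar cover graphs have dimension $\Oh(k)$. These
bounds are also optimal up to constants; the previous ones were cubic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All posets here are finite. The \emph{dimension} $\dim(P)$ of a poset $P$,
defined by Dushnik and Miller~\cite{DM}, is the smallest positive number of linear
orders whose intersection is the order of $P$. For $n\ge2$, the \emph{standard
example} of order $n$ consists of two antichains $a_1,\dots,a_n$ and
$b_1,\dots,b_n$ whose only relations are $a_i<b_j$ for $i\ne j$. Its dimension
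is $n$. Write $\se(P)$ for the largest order of a standard example that is a
subposet of $P$, with $\se(P)=1$ if there is none. Thus $\se(P)\le\dim(P)$. A
class of posets is \emph{$\dim$-bounded} if, conversely, dimension is bounded on
it by a function of $\se$.

Planarity does not bound dimension. Trotter~\cite{T78} placed arbitrarily large
standard examples in posets with planar cover graphs, and Kelly~\cite{K} did so
in posets with planar diagrams. After about four decades, Blake, Hodor, Micek,
Seweryn, and Trotter~\cite{PD1} showed that standard examples are the only
obstruction: if the cover graph of $P$ is planar, then
$\dim(P)\le 64\se(P)^6(\se(P)+3)^2+12$. Linear bounds have been obtained under
extra hypotheses. Blake, Micek, and Trotter~\cite{BMT} proved
$\dim(P)\le2\se(P)+2$ when $P$ also has a unique minimal element, and the authors
of~\cite{PD1} proved $\dim(P)\le96\se(P)+672$ when $P$ has a planar
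diagram~\cite{PD2}. We show that no extra hypothesis is needed.

\begin{theorem}\label{thm:se}
If $P$ has a planar cover graph, or is a subposet of a poset with a planar cover
graph, then $\dim(P)\le 2888\se(P)+12$.
\end{theorem}

The proof is constructive. Given a poset with a planar cover graph, it produces
in polynomial time a realizer whose size is within a constant factor of the
optimum; see the end of Section~\ref{sec:main}.

A parallel line of work bounds dimension by the height $h$, the largest size of a
chain. For planar cover graphs, the first such bound is due to Streib and
Trotter~\cite{ST}. It was lowered to $\Oh(h^6)$ by Kozik, Micek, and
Trotter~\cite{KMT} and to $\Oh(h^3)$ by Gorsky and Seweryn~\cite{GS}, who also
proved the bound $\Oh(k^3)$ for $k$-outerplanar cover graphs. Joret, Micek, and
Wiechert~\cite{JMW} found a linear bound for planar diagrams. Whether a linear
bound holds for planar cover graphs is left open in~\cite{JMW,GS}. It does.

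\begin{theorem}\label{thm:height}
Posets of height $h$ with planar cover graphs have dimension $\Oh(h)$. Posets with
$k$-outerplanar cover graphs have dimension $\Oh(k)$.
\end{theorem}

Kelly's posets have $\Oh(n)$ elements and contain the standard example of order
$n$, so all three bounds have the right order of growth. We have not tried to
optimize the constants. Joret, Micek, Pilipczuk, and Walczak~\cite{JMPW} proved
$\dim$-boundedness for cover graphs of bounded treewidth, and it is conjectured
in~\cite{PD1} for cover graphs excluding any fixed minor. We do not settle that
conjecture.

\section{Outline of the proof}

The first two steps are known. Unfolding~\cite{ST} lets us assume that one element
$x_0$ lies below the second entry of each incomparable pair under consideration.
Shadows~\cite{BMT,PD1} then let us assume that these second entries are ordered
from left to right within every strict alternating cycle. We quote the first step.
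Sections~\ref{sec:topology} and~\ref{sec:reduction} give a short proof of the
second, following the plan of~\cite{PD1}.

From there, \cite{PD1} colors six auxiliary graphs, each with a number of colors
depending on $\se(P)$, and takes the product of the colorings. We use one graph.
Its edges, called \emph{links}, are modeled on the shifted edges of~\cite{PD1}.
Every strict alternating cycle contains a link. Two consecutive links either
compose to a link or form a \emph{break}, and in the absence of breaks a path of
links yields a standard example of the same order. This last point rests on a
forbidden pattern, known as ABAB-freeness in the study of geometric
hypergraphs~\cite{KP,AKP}.

The main new fact is that \emph{a constant number of colors destroys all breaks}.
We cut a depth-first search tree into layers so that the relevant links cross few
layers, and we show that one layer cannot hold a deeply nested system of breaks.
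Consequently $\se(P)$ enters the count only once, when we color by longest paths.
This occupies Sections~\ref{sec:traps}--\ref{sec:key}.

For Theorem~\ref{thm:height}, we split the standard example so obtained into five
parts. One lies in a Kelly poset, and the others are covered by a lemma of Gorsky
and Seweryn~\cite{GS}. A related result, that large standard examples force large
Kelly posets, is announced in~\cite{PD1}; we do not use it.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$. The edges of a cover graph are directed from the
smaller element to the larger, and a \emph{dipath} is a directed path. Paths,
cycles, and connectivity otherwise ignore directions. Let $U[v]$ be the set of
elements $w\ge v$, and let $[u,v]=\{w:u\le w\le v\}$. We identify a set of
elements with the subgraph it induces, and a subgraph of a plane graph with its
drawing.

\subsection{Dimension}
Let $\Inc(P)$ be the set of ordered pairs of incomparable elements of $P$. For a
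pair $(a,b)$, we call $a$ its \emph{row} and $b$ its \emph{column}. A \emph{strict
alternating cycle} is a sequence $(a_1,b_1),\dots,(a_k,b_k)$ in $\Inc(P)$, with
$k\ge2$, such that $a_i\le b_j$ exactly when $j\equiv i+1\pmod k$. Its columns
form an antichain. A set of pairs is \emph{reversible} if it contains no strict
alternating cycle. For $I\subseteq\Inc(P)$, let $\dim_P(I)$ be the least positive
number of reversible sets covering $I$. By Trotter and Moore~\cite{TM},
$\dim(Q)=\dim_P(\Inc(Q))$ for every subposet $Q$ of $P$.

If $I$ is partitioned so that each strict alternating cycle in $I$ lies in one
part, then $\dim_P(I)$ is the largest dimension of a part, since the parts can
share colors. The next observation is also standard~\cite{PD1,PD2}.

\begin{proposition}\label{prop:easy}
Let $X$ contain the columns of $I\subseteq\Inc(P)$, and let $\prec$ be a strict
partial order on $X$ that is linear on the columns of each strict alternating
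cycle in $I$. Then two reversible sets cover all $(a,b)\in I$ for which there are
no $v_1,v_2\in X\cap U[a]$ with $v_1\prec b\prec v_2$.
\end{proposition}

\begin{proof}
In a strict alternating cycle in $I$, the pair with the last column has a suitable
$v_1$, and the pair with the first column has a suitable $v_2$. So the pairs
without $v_1$ form a reversible set, as do the pairs without $v_2$.
\end{proof}

\subsection{Unfolding}
The following reduction is due to Streib and Trotter~\cite{ST}; this form is proved
in~\cite[Subsection~3.6]{PD1}. Here $P^{-1}$ is the dual poset and
$I^{-1}=\{(b,a):(a,b)\in I\}$.

\begin{lemma}\label{lem:unfold}
Let $P$ have a planar cover graph and let $I\subseteq\Inc(P)$. There are a poset
$Q$, a minimal element $x_0$ of $Q$, and $J\subseteq\Inc(Q)$ such that
\begin{enumerate}
\item the cover graph of $Q$ is a minor of the cover graph of $P$;
\item $Q-x_0$ is a subposet of $P$ and $J\subseteq I$, or $Q-x_0$ is a subposet of
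$P^{-1}$ and $J\subseteq I^{-1}$;
\item $x_0\le b$ for all $(a,b)\in J$, and $\dim_P(I)\le2\dim_Q(J)$.
\end{enumerate}
\end{lemma}

\section{Topology of an instance}\label{sec:topology}

An \emph{instance} $(P,x_0,I)$ consists of a poset $P$, a minimal element $x_0$,
and a set $I\subseteq\Inc(P)$ whose columns lie in $B=U[x_0]$. It comes with a
planar drawing of the cover graph $G$ having $x_0$ on the exterior face, and with
a curve in that face ending at $x_0$, called the \emph{anchor}. Fix an instance.

\subsection{Trees}
Let $T$ be a tree in $G$ containing $x_0$, and let $T[v]$ be its path from $x_0$
to $v$. We write $u\anc v$ if $u\in T[v]$; then $u$ is an \emph{ancestor} of $v$
and $v$ is a \emph{descendant} of $u$. Let $u\wedge v$ be the last common vertex
of $T[u]$ and $T[v]$. If neither of $u,v$ is an ancestor of the other, these paths
leave $u\wedge v$ by different edges. Scan the edges at $u\wedge v$ clockwise,
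starting from the last edge of $T[u\wedge v]$, or from the anchor if
$u\wedge v=x_0$. If the edge of $T[u]$ comes first, we write $u\lhd v$ and say
that $u$ is \emph{left} of $v$. We use the following facts freely.
\begin{itemize}[noitemsep]
\item The relation $\lhd$ is transitive and is inherited by descendants.
\item If $u\lhd v$, then an ancestor of $u$ is an ancestor of $v$ or is left of
$v$, and symmetrically.
\item If $v_1\lhd v_2\lhd v_3$, then $v_1\wedge v_3\anc v_2$.
\end{itemize}
If an edge outside $T$ has an end $u$ in $T$, we may subdivide it and add the new
vertex to $T$ as a leaf attached to $u$. We call this leaf a \emph{stub}. The next
lemma applies equally after stubs are added.

\begin{lemma}\label{lem:sep}
Let $v_1\lhd v_2\lhd v_3$, and let $W$ be a connected subgraph that contains $v_1$
and $v_3$ and avoids $T[v_2]$.
\begin{enumerate}
\item The union of $W$ and the path of $T$ between $v_1$ and $v_3$ contains a
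cycle with $v_2$ in its interior.
\item Suppose that $v_4\lhd v_1$ or $v_3\lhd v_4$, and that $W$ avoids $T[v_4]$.
Then every connected subgraph containing $v_2$ and $v_4$ meets
$W\cup T[v_1]\cup T[v_3]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a shortest path in $W$ from $T[v_1]$ to $T[v_3]$. Its ends $v_1',v_3'$ are
not on $T[v_2]$, so $v_1'\lhd v_2\lhd v_3'$. With the path of $T$ between $v_1'$
and $v_3'$, it forms a cycle. The anchor is outside this cycle. The path $T[v_2]$
leaves $T[v_1']\cup T[v_3']$ between the two branches, hence into the interior,
and it does not meet the cycle again. In (ii) we have $v_4\lhd v_1'$ or
$v_3'\lhd v_4$, so $T[v_4]$ leaves on the side of the anchor and stays in the
exterior.
\end{proof}

An \emph{out-tree} is a spanning tree of $B$ whose edges are directed away from
$x_0$. The \emph{leftmost out-tree} is built by depth-first search from $x_0$,
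trying the outgoing edges of each vertex from left to right. As $G$ is acyclic,
all of $U[u]$ has been visited when the search finishes $u$. So in this tree
\begin{equation}\label{eq:LP}
u\lhd v\ \Longrightarrow\ u\not\le v,
\qquad\text{and hence}\qquad
w\anc u\lhd v,\ w\le v\ \Longrightarrow\ w\anc v.
\end{equation}

\subsection{Shadows}
For $x_0\le y\le b$, let $\shad(y,b)$ be the union of the plane graph $[y,b]$ and
its bounded faces. Its complement is connected and unbounded, so it contains the
interior of every cycle that it contains.

\begin{lemma}\label{lem:shad}
Let $x_0\le y\le b$.
\begin{enumerate}
\item If $a\not\le b$, then $U[a]$ is contained in $\shad(y,b)$ or is disjoint
from it.
\item If $y\le v$ and $v\in\shad(y,b)$, then $\shad(y,v)\subseteq\shad(y,b)$.
\item Among the vertices on the boundary of $\shad(y,b)$ there is a greatest one,
denoted by $\Top(y,b)$. Moreover, $\shad(y,\Top(y,b))=\shad(y,b)$.
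\end{enumerate}
\end{lemma}

\begin{proof}
For (i), note that $U[a]$ is connected and avoids $[y,b]$. For (ii), a dipath from
$y$ to $v$ has an initial part in $[y,b]$, and the remainder, if any, lies in the
bounded face containing $v$.

For (iii), suppose that $z$ and $z'$ are two maximal boundary vertices. The set
$X=[z,b]\cup[z',b]$ is connected through $b$, and $[y,b]\setminus X$ is connected
through $y$. The edges between these sets thus form a minimal cut, that is, a cycle
in the dual of $[y,b]$. So the walk around the exterior face traverses them at
most twice in total. But the only vertices of $X$ on this walk are $z$ and $z'$,
which are not adjacent, so there are at least four such traversals. Hence
$\Top(y,b)$ exists. The graph $[y,\Top(y,b)]$ contains the whole boundary, which
gives the last assertion.
\end{proof}

For $b\in B$, define
\[
x_0(b)=x_0,\qquad x_{i+1}(b)=\Top(x_i(b),b),\qquad \shad_i(b)=\shad(x_i(b),b).
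\]
The elements $x_i(b)$ increase strictly until they reach $b$, and
$\shad_{i+1}(b)\subseteq\shad_i(b)$.

\begin{lemma}\label{lem:agree}
If $x_i(b)\le v$ and $v\in\shad_i(b)$, then $x_j(v)=x_j(b)$ for all $j\le i$, and
$\shad_j(v)=\shad_j(b)$ for all $j<i$.
\end{lemma}

\begin{proof}
Let $j<i$ and suppose that $y=x_j(v)=x_j(b)$. By Lemma~\ref{lem:shad},
\[
\shad_j(b)=\shad(y,x_{j+1}(b))\subseteq\shad(y,v)\subseteq\shad_j(b).
\]
So the two shadows coincide, and so do their tops. The lemma follows by induction.
\end{proof}

\subsection{Ordering elements in $B$}
For $c,c'\in B$, write $c\prec c'$ if $c$ and $c'$ are incomparable and, in every
out-tree and for every $w\in B$,
\begin{equation}\label{eq:prec}
w\le c,\ w\not\le c'\ \Longrightarrow\ w\lhd c',
\qquad\qquad
w\not\le c,\ w\le c'\ \Longrightarrow\ c\lhd w.
\end{equation}
In particular, $c\prec c'$ implies $c\lhd c'$ in every out-tree. We write
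$c\preceq c'$ if $c\prec c'$ or $c=c'$. Reflecting the drawing reverses both
$\lhd$ and $\prec$. It is immediate from~\eqref{eq:prec} that
\begin{equation}\label{eq:interval}
c\prec c'\prec c'',\quad w\in B,\quad w\le c,\quad w\le c''
\quad\Longrightarrow\quad w\le c'.
\end{equation}
The relation $\prec$ is transitive. Indeed, let $c\prec c'\prec c''$. Then $c$ and
$c''$ are incomparable by~\eqref{eq:interval}. If $w\le c$ and $w\not\le c''$,
then $w\lhd c''$ if $w\le c'$, and $w\lhd c'\lhd c''$ otherwise. The second
implication is symmetric.

\begin{lemma}\label{lem:order}
If $c,c'\in B$ satisfy $c\notin\shad_0(c')$ and $c'\notin\shad_0(c)$, then
$c\prec c'$ or $c'\prec c$.
\end{lemma}

\begin{proof}
The two elements are incomparable. Put $K=[x_0,c]\cap[x_0,c']$,
$X=[x_0,c]\setminus K$, and $X'=[x_0,c']\setminus K$. These three sets are
connected, and every out-tree $T$ restricts to a spanning tree of $K$. By
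assumption, $X$ lies in the exterior face of $K\cup X'$, and $X'$ lies in the
exterior face of $K\cup X$.

List the edges from $K$ to $X\cup X'$ in the order in which they are met by
walking clockwise around the exterior face of $K$ from the anchor. Deleting the
edges of $K$ outside $T$ does not change this order. So, for every $T$, it is the
left-to-right order of the stubs of these edges. If an edge to $X'$ were listed
between two edges to $X$, then Lemma~\ref{lem:sep}(i) would give a cycle in
$K\cup X$ around $X'$, which is impossible. The same holds with $X$ and $X'$
exchanged.

Hence we may assume that all edges to $X$ precede all edges to $X'$. Then
$w\lhd w'$ for all $w\in X$ and $w'\in X'$ in every out-tree, and $c\prec c'$.
\end{proof}

\section{Reduction to an ordered instance}\label{sec:reduction}

An instance is \emph{ordered} if the columns of every strict alternating cycle in
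$I$ are linearly ordered by $\prec$. The next statement is a variant of the
reduction to good instances in~\cite[Section~5]{PD1}.

\begin{proposition}\label{prop:reduce}
For every instance $(P,x_0,I)$ there is an ordered instance $(P',y,I')$ such that
$P'$ is induced by an upset of $P$, $I'\subseteq I$, and
$\dim_P(I)\le2\dim_{P'}(I')+2$.
\end{proposition}

\begin{proof}
For $v\in B\setminus\{x_0\}$, take the largest $i$ with $x_i(v)\ne v$, and choose
as the parent of $v$ an element of $[x_i(v),v]$ covered by $v$. This defines an
out-tree $T$. By Lemma~\ref{lem:agree} and induction, $x_j(v)\anc v$ for all $j$.
We claim that for $c,v\in B$,
\begin{equation}\label{eq:through}
v\in\shad_i(c)\quad\Longrightarrow\quad x_i(c)\anc v .
\end{equation}
Indeed, $T[v]$ starts on the exterior face of $G$, so it meets $[x_i(c),c]$ in
some $w$. Lemma~\ref{lem:agree} gives $x_i(c)=x_i(w)\anc w\anc v$.

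Call $(a,b)\in I$ \emph{risky} if $v_1\lhd b\lhd v_2$ for some
$v_1,v_2\in B\cap U[a]$. By Proposition~\ref{prop:easy}, two reversible sets cover
the other pairs. If $(a,b)$ is risky and $c\in B$, then
\begin{equation}\label{eq:risky}
a\not\le c,\quad a\in\shad_i(c)\quad\Longrightarrow\quad b\in\shad_i(c).
\end{equation}
To see this, note that $\shad_i(c)$ contains $U[a]$. By~\eqref{eq:through} and
Lemma~\ref{lem:shad}(ii), it also contains the path of $T$ between $v_1$ and
$v_2$. By Lemma~\ref{lem:sep}(i), it contains a cycle around $b$.

The \emph{level} of $(a,b)$ is the least $j$ with $a\notin\shad_j(b)$, and its
\emph{root} is $x_j(b)$.

\begin{claim}\label{cl:levels}
Let $(a_1,b_1),\dots,(a_k,b_k)$ be a strict alternating cycle of risky pairs whose
levels have the same parity. Then the pairs have a common level and a common root
$y$, and $b_\beta\notin\shad(y,b_\alpha)$ whenever $\alpha\ne\beta$.
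\end{claim}

\begin{proof}
Indices are cyclic. Let $j$ be the least level in the cycle. Suppose that $i<j$
and that all $x_i(b_\alpha)$ coincide. Since $a_\alpha\in\shad_i(b_\alpha)$,
Lemma~\ref{lem:shad} gives $b_{\alpha+1}\in\shad_i(b_\alpha)$ and
$\shad_i(b_{\alpha+1})\subseteq\shad_i(b_\alpha)$. So these shadows are all equal,
and all $x_{i+1}(b_\alpha)$ coincide. By induction, $y=x_j(b_\alpha)$ does not
depend on $\alpha$.

Next, for $\beta\ne\alpha$,
\begin{equation}\label{eq:walk}
b_\beta\in\shad_j(b_\alpha)\quad\Longrightarrow\quad a_\alpha\in\shad_j(b_\alpha).
\end{equation}
Indeed, $a_{\beta-1}\le b_\beta$ and $a_{\beta-1}\not\le b_\alpha$, so
$a_{\beta-1}\in\shad_j(b_\alpha)$. If $\beta-1\neq\alpha$, then~\eqref{eq:risky}
gives $b_{\beta-1}\in\shad_j(b_\alpha)$, and we repeat the argument.

If the levels differ, then some $(a_\alpha,b_\alpha)$ has level at least $j+2$
while $(a_{\alpha+1},b_{\alpha+1})$ has level $j$. Then $a_\alpha$, and with it
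$b_{\alpha+1}$, lies in $\shad_{j+1}(b_\alpha)$. By~\eqref{eq:through} and
Lemma~\ref{lem:agree}, $\shad_j(b_{\alpha+1})=\shad_j(b_\alpha)$, and this set
contains $b_\alpha$. Now~\eqref{eq:walk} gives
$a_{\alpha+1}\in\shad_j(b_{\alpha+1})$, a contradiction. So all levels equal $j$,
and~\eqref{eq:walk} yields the last assertion.
\end{proof}

By the claim, there are $j$ and $y$ such that the set $I'$ of risky pairs with
level $j$ and root $y$ satisfies $\dim_P(I)\le2\dim_P(I')+2$. Obtain $P'$ by
deleting all elements smaller than $y$. No row or column of $I'$ is deleted. The
element $y$ is minimal in $P'$ and lies on the exterior face of the inherited
drawing. If $y\ne x_0$, take as the new anchor the last edge of $T[y]$. The sets
$\shad(y,b)$ are unchanged, so $(P',y,I')$ is ordered by Claim~\ref{cl:levels} and
Lemma~\ref{lem:order}.
\end{proof}

\section{Traps}\label{sec:traps}

Fix an instance, and let $T$ be its leftmost out-tree. We say that $a'$
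\emph{traps $a$ at $(s,t,m)$} if $s\prec t\prec m$ and
\[
a\not\le s,\quad a\le t,\quad a\not\le m,
\qquad\qquad
a'\le s,\quad a'\not\le t,\quad a'\le m.
\]
The \emph{landing} of the trap is the first vertex of $T[s]$ that lies in $U[a']$.
Informally, dipaths from $a'$ to $s$ and $m$ close up with $T$ to a curve that
surrounds $U[a]$.

\begin{lemma}\label{lem:trap}
Let $a'$ trap $a$ at $(s,t,m)$, with landing $u$.
\begin{enumerate}
\item If $r\in B\cap U[a]$ and $m\lhd r$, then $a'\le w\le m$ for some $w\anc r$.
In particular, $a'\le r$.
\item We have $u\lhd t$ and $u\ne a'$. Let $Q$ be a dipath from $a'$ to $u$, and
let $\lambda$ be the stub of its last edge at $u$. If $\ell\in B\cap U[a]$ and
$\ell\lhd s$, then $\lambda\lhd\ell$ and $u\anc\ell$. In particular,
$a'\le\ell\wedge s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $W$ be the union of dipaths from $a'$ to $s$ and to $m$. It avoids $T[t]$.
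The connected graph $U[a]$ contains $t$ and $r$ and avoids $W\cup T[s]\cup T[m]$.
By Lemma~\ref{lem:sep}(ii), $W$ meets $T[r]$ in some $w$. If $w\le s$, then
$w\lhd t$ by~\eqref{eq:prec}, which is incompatible with $w\anc r$ and $t\lhd r$.
So $w\le m$.

(ii) As $u\anc s$ and $u\not\le t$, we have $u\lhd t\lhd m$. Thus $u\not\le m$
by~\eqref{eq:LP}, and $u\ne a'$. The last edge of $Q$ is not in $T$, by the choice
of $u$, so $\lambda$ is defined.

Let $W$ consist of $Q$ cut at $\lambda$ and a dipath from $a'$ to $m$. It avoids
$T[t]$, and it has no vertex in $U[u]$. It also avoids $T[\ell]$. Indeed, a vertex
$w\in W\cap T[\ell]$ is below $s$ or $m$, so $w\anc s$ by~\eqref{eq:LP}, and then
$u\anc w$ by the choice of $u$.

Now $\lambda\lhd t\lhd m$, and $U[a]$ contains $t$ and $\ell$ while avoiding
$W\cup T[\lambda]\cup T[m]$. So Lemma~\ref{lem:sep}(ii) excludes
$\ell\lhd\lambda$. Since $\ell$ is not an ancestor of $u$, we get
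$\lambda\lhd\ell\lhd s$. Therefore $u=\lambda\wedge s\anc\ell$.
\end{proof}

The next lemma says that an element which reaches both deep inside and outside two
nested traps must pass its outer comparability to the outer trap.

\begin{lemma}\label{lem:cross}
Let $a'$ trap $a$ at $(s_0,t_0,m_0)$, and let $a''$ trap $a'$ at $(s,t,m)$, where
$t_0\preceq s$. Suppose that an element $a^*$ and $\ell,c,r\in B$ satisfy
\begin{enumerate}
\item $\ell\prec c$, \ $a^*\le\ell$, \ $a^*\not\le c$, \ and $a^*\le r$;
\item $a\le\ell$, \ $\ell\lhd s_0$, \ and $a'\le\ell\wedge c$;
\item $m\lhd r$ \ and \ $m\wedge r\anc c$.
\end{enumerate}
Then $a''\le r$.
\end{lemma}

\begin{proof}
Let $u$, $Q$, and $\lambda$ be given by Lemma~\ref{lem:trap}(ii) for the first
trap. Then $\lambda\lhd\ell$, and $u$ is the first vertex of $T[\ell]$ in $U[a']$.
Hence $u\anc c$ and $a^*\not\le u$. Since $u\lhd t_0$, all descendants of $u$,
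including $\ell$ and $c$, are left of $s$.

Let $Q_\ell$ and $Q_r$ be dipaths from $a^*$ to $\ell$ and $r$. Each
$w\in Q_\ell\cap B$ satisfies $w\lhd c\lhd s\lhd m$ by~\eqref{eq:prec}. So
by~\eqref{eq:LP},
\begin{equation}\label{eq:noB}
\text{no vertex of $Q_\ell\cap B$ is below $s$ or $m$.}
\end{equation}

Suppose that $a''\not\le r$. Let $W_s$ and $W_m$ be dipaths from $a''$ to $s$ and
$m$. They avoid $T[t]$ and $T[r]$. The graph $U[a']\cup Q_\ell\cup Q_r$ is
connected and contains $t$ and $r$. By Lemma~\ref{lem:sep}(ii), it meets
$\Gamma=W_s\cup W_m\cup T[s]\cup T[m]$.

The set $U[a']$ avoids $\Gamma$. So does $Q_r$. It avoids $W_s\cup W_m$ because
$a''\not\le r$. A vertex of $Q_r$ in $T[s]\cup T[m]$ would be an ancestor of $r$
by~\eqref{eq:LP}, hence of $m\wedge r$, and this would give $a^*\le c$. Thus
$Q_\ell$ meets $\Gamma$ in some $w$. By~\eqref{eq:noB}, $w\notin B$, so
$w\in W_s\cup W_m$.

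Let $Y$ be the union of three dipaths: $W_m$, the part of $W_s$ or $W_m$ from
$a''$ to $w$, and the part of $Q_\ell$ from $w$ to $\ell$. Then $Y$ is connected,
lies in $U[a'']$, and contains $\ell$ and $m$.

Let $W$ consist of $Q$ cut at $\lambda$ and a dipath from $a'$ to $t$. It avoids
$T[m]$, as $a'\not\le m$. It avoids $T[\ell]$ too: the vertices of $T[\ell]$ in
$U[a']$ are descendants of $u$, and these are neither smaller than $u$ nor,
by~\eqref{eq:LP}, below $t$. Since $\lambda\lhd\ell\lhd t\lhd m$,
Lemma~\ref{lem:sep}(ii) shows that $Y$ meets $W\cup T[u]\cup T[t]$.

No vertex of $Y$ is below $t$, so $Y$ meets $Q\cup T[u]$. The path $Q_\ell$ has no
vertex below $u$. The paths $W_s$ and $W_m$ avoid $Q\subseteq U[a']$. The dipath
from $a''$ to $w$ avoids $T[u]$, because $w\notin B$. So $W_m$ contains a vertex
$w'\anc u\anc\ell$. Then $w'\anc m$ by~\eqref{eq:LP}, so
$w'\anc\ell\wedge m\anc t$. This gives $a''\le t$, a contradiction.
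\end{proof}

\section{Links: definitions and the coloring lemma}\label{sec:links}

Fix an ordered instance $(P,x_0,I)$. From now on, \emph{column} means a column of
a pair in $I$. A pair $(a,b)\in I$ is \emph{central} if $a\le\ell$ and $a\le r$
for some columns $\ell\prec b\prec r$. By Proposition~\ref{prop:easy}, two
reversible sets cover the other pairs. By~\eqref{eq:interval}, the row of a
central pair is not in $B$.

An \emph{ordered standard example} of order $n\ge2$ consists of rows
$a_1,\dots,a_n\notin B$ of pairs in $I$ and columns $c_1\prec\dots\prec c_n$ such
that $a_i\le c_j$ exactly when $i\ne j$. These elements do form a standard
example: the $a_i$ are pairwise incomparable because $a_i\le a_j$ with $i\neq j$
would give $a_i\le c_i$, and no $c_j$ is below any $a_i$ because $a_i\notin B$.
Let $\omega$ be the largest order of an ordered standard example, or $1$ if there
is none. Our goal is the following.

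\begin{theorem}\label{thm:ordered}
Every ordered instance satisfies $\dim_P(I)\le722\,\omega+2$.
\end{theorem}

Let $p=(a,b)$ and $p'=(a',b')$ be central pairs. A \emph{link} from $p$ to $p'$ is
a tuple $(p,p',s,t)$, where $s$ and $t$ are columns and
\[
b\preceq s\prec t\preceq b',\qquad
a\not\le s,\quad a\le t,\qquad a'\le s,\quad a'\not\le t.
\]
Since $b\prec b'$, the links form an acyclic digraph. We say that a link is
\emph{in} a set $X$ of pairs if $p,p'\in X$; there is no further restriction on
$s$ and $t$.

\begin{lemma}\label{lem:link}
Every strict alternating cycle of central pairs contains a link.
\end{lemma}

\begin{proof}
Let $c_1\prec\dots\prec c_k$ be the columns of the cycle. Let $p_i$ be its pair
whose row is below $c_i$, and let $c_{\pi(i)}$ be the column of $p_i$. Then $\pi$
has no fixed point, so $\pi(1)>1$ and $\pi(k)<k$. Hence $\pi(i)\ge i+1$ and
$\pi(i+1)\le i$ for some $i$. Now $(p_{i+1},p_i,c_i,c_{i+1})$ is a link.
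\end{proof}

Consider consecutive links $(p_1,p_2,s_1,t_1)$ and $(p_2,p_3,s_2,t_2)$, where
$p_i=(a_i,b_i)$. We have $s_1\prec t_1\preceq b_2\preceq s_2\prec t_2$. The two
links form a \emph{left break} if $a_1\not\le t_2$, and a \emph{right break} if
$a_3\not\le s_1$. If neither holds, then $(p_1,p_3,s_1,t_2)$ is a link. In a left
break, $a_2$ traps $a_1$ at $(s_1,t_1,t_2)$.

\begin{lemma}\label{lem:path}
If a set $X$ of central pairs contains no break, then $\dim_P(X)\le\omega$.
\end{lemma}

\begin{proof}
Let $(p_i,p_{i+1},s_i,t_i)$, for $i\in[n-1]$, be a path of links in $X$, where
$n\ge2$ and $p_i=(a_i,b_i)$. By induction, $(p_i,p_j,s_i,t_{j-1})$ is a link
whenever $i<j$. Thus $a_i\le t_{j-1}$ and $a_j\le s_i$ for $i<j$.

Let $1<j<n$. Neither $t_{j-1}$ nor $s_j$ is above $a_j$, and we claim that one of
them is above all the other $a_i$. If not, there are $i<j<k$ with $a_i\not\le s_j$
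and $a_k\not\le t_{j-1}$. Then $t_{j-1}\ne s_j$, and $a_k$ traps $a_i$ at
$(s_i,t_{j-1},s_j)$. Since $a_i\le t_{k-1}$ and $s_j\prec t_{k-1}$,
Lemma~\ref{lem:trap}(i) gives $a_k\le t_{k-1}$, which is false.

Let $c_j$ be the column just found, and put $c_1=s_1$ and $c_n=t_{n-1}$. We obtain
an ordered standard example, so $n\le\omega$. Now color each $p\in X$ by the
largest number of pairs on a path of links in $X$ starting at $p$. No color class
contains a link, so each is reversible by Lemma~\ref{lem:link}.
\end{proof}

A link from $(a,b)$ to $(a',b')$ is \emph{left-tied} if $a$ and $a'$ are both below
some column $\ell\prec b$. It is \emph{right-tied} if they are both below some
column $r\succ b'$. Reflecting the drawing turns a link $(p,p',s,t)$ into
$(p',p,t,s)$ and exchanges the left and right notions. By centrality,
Lemma~\ref{lem:trap}(ii), and this symmetry,
\begin{equation}\label{eq:tied}
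\begin{aligned}
&\text{the first link of a left break is left-tied, and}\\
&\text{the second link of a right break is right-tied.}
\end{aligned}
\end{equation}
Call a left break \emph{tied} if both its links are left-tied, and a right break
\emph{tied} if both its links are right-tied. The next lemma is proved in
Section~\ref{sec:key}.

\begin{lemma}\label{lem:key}
The central pairs can be colored with $19$ colors so that no color class contains
a tied left break.
\end{lemma}

\begin{lemma}[Coloring lemma]\label{lem:coloring}
The central pairs can be colored with $722$ colors so that no color class contains
a break.
\end{lemma}

\begin{proof}[Proof assuming Lemma~\ref{lem:key}]
Lemma~\ref{lem:key} and its mirror image partition the central pairs into $19^2$
sets containing no tied left break and no tied right break. Let $Y$ be one of
these sets. \emph{Mark} a pair of $Y$ if some right-tied link in $Y$ ends at it.
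It suffices to show that every break in $Y$ involves a marked and an unmarked pair.

Let $e_1=(p_1,p_2,s_1,t_1)$ and $e_2=(p_2,p_3,s_2,t_2)$ be a left break in $Y$,
where $p_i=(a_i,b_i)$. By~\eqref{eq:tied}, $e_1$ is left-tied, so $e_2$ is not.
Let $e=(p,p_2,s,t)$ be any link in $Y$ ending at $p_2$. Then $s\prec b_2$ and
$a_2\le s$. As $e_2$ is not left-tied, $a_3\not\le s$. In other words, $e$ and
$e_2$ form a right break.

Taking $e=e_1$ shows that $e_2$ is right-tied, so $p_3$ is marked. Since $Y$ has no
tied right break, no such $e$ is right-tied, so $p_2$ is unmarked.

We have also seen that each left break in $Y$ is a right break. By symmetry, each
right break in $Y$ is a left break, so all breaks have been considered.
\end{proof}

Theorem~\ref{thm:ordered} follows from Lemmas~\ref{lem:path}
and~\ref{lem:coloring}, with two more sets for the pairs that are not central.

\section{Links: the proof of Lemma~\ref{lem:key}}\label{sec:key}

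We keep the ordered instance, and $T$ is again the leftmost out-tree.

\subsection{Layers}
For a central pair $p=(a,b)$, let $f(p)$ be the last common vertex of $T[b]$ and
all paths $T[\ell]$ with $\ell\in B\cap U[a]$ and $\ell\lhd b$. Call $p$
\emph{steep} if $f(p)\lhd r$ for some $r\in B\cap U[a]$.

Suppose that $(p,p',s,t)$ is the first link of a left break, and let $u$ be the
landing of the corresponding trap. By Lemma~\ref{lem:trap}(ii), $u$ is an ancestor
of $s$ and of all the vertices $\ell$ above. There is at least one such $\ell$, so
$u\anc b$ as well. Therefore
\begin{equation}\label{eq:foot}
u\anc f(p)\qquad\text{and}\qquad f(p)\lhd t.
\end{equation}
In particular, $p$ is steep. So one color suffices for all pairs that are not
steep.

Let $v\anc v'$. A tuple $(a^*,\ell,c,r)$ with $\ell,c,r\in B$ \emph{spans} the path
of $T$ from $v$ to $v'$ if
\[
\ell\prec c,\qquad a^*\le\ell,\quad a^*\not\le c,\quad a^*\le r,
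\qquad v'\anc\ell\wedge c,\qquad v\lhd r.
\]
It then spans every subpath. For $v\in B$, let $d(v)$ be the least number of
subpaths into which the vertices of $T[v]$ can be partitioned so that each subpath
is spanned or is a single vertex. The function $d$ is nondecreasing along $T[v]$.
If $v\anc v'$, $v\ne v'$, and $d(v)=d(v')$, then $v$ lies in the last subpath of an
optimal partition for $v'$. So the path from $v$ to $v'$ is spanned.

\begin{claim}\label{cl:lip}
If $(p,p',s,t)$ is a left-tied link between steep pairs, then one of $f(p)$ and
$f(p')$ is an ancestor of the other, and $|d(f(p))-d(f(p'))|\le2$.
\end{claim}

\begin{proof}
Write $p=(a,b)$ and $p'=(a',b')$. Let $r$ and $r'$ witness steepness, and let
$\ell\prec b$ be a column above $a$ and $a'$. Since
$\ell\prec b\preceq s\prec t\preceq b'$, we have
\[
f(p)\anc\ell\wedge b\qquad\text{and}\qquad
f(p')\anc\ell\wedge b'\anc\ell\wedge t\anc\ell\wedge b.
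\]
The path from $f(p)$ to $\ell\wedge b$ is spanned by $(a,\ell,b,r)$. The path from
$f(p')$ to $\ell\wedge t$ is spanned by $(a',s,t,r')$. The part of
$T[\ell\wedge b]$ after $\ell\wedge t$, if nonempty, starts at a vertex left of
$t$ and is spanned by $(a,\ell,b,t)$. So at most two spanned paths cover the path
between $f(p)$ and $f(p')$.
\end{proof}

\subsection{Nested breaks}
Fix a residue modulo $3$, and let $X_0$ be the set of steep pairs $p$ for which
$d(f(p))$ has this residue. Let $X_{i+1}$ be the set of first pairs of tied left
breaks in $X_i$. Then $X_{i+1}\subseteq X_i$, and $X_i\setminus X_{i+1}$ contains
no tied left break. The next claim therefore gives a coloring with $1+3\cdot6=19$
colors, which proves Lemma~\ref{lem:key}.

\begin{claim}
$X_6=\emptyset$.
\end{claim}

\begin{proof}
Suppose that $p_0\in X_6$. For $i=0,1,2,3$ in turn, choose a tied left break in
$X_{5-i}$ whose first pair is $p_i$, and call its middle pair $p_{i+1}$. Let
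$p_5\in X_2$ be the \emph{last} pair of the fourth of these breaks. Choose a tied
left break in $X_1$ with first pair $p_5$ and middle pair $p_6$. Finally, choose
one in $X_0$ with first pair $p_6$ and middle pair $p_7$.

Write $p_i=(a_i,b_i)$. For $i\in\{0,1,2,3,5,6\}$, the break starting at $p_i$
shows that
\[
\text{$a_{i+1}$ traps $a_i$ at some $(s_i,t_i,m_i)$, where
$b_i\preceq s_i\prec t_i\preceq b_{i+1}$.}
\]
Moreover, $m_3\preceq b_5$, and there is a left-tied link from $p_4$ to $p_5$.

For $p\in X_0$, let $z(p)$ be the first vertex of $T[f(p)]$ at which $d$ equals
$d(f(p))$. By Claim~\ref{cl:lip}, the two ends of a left-tied link in $X_0$ have
the same value of $d\circ f$, and hence the same $z(p)$. So $z=z(p)$ is common to
all pairs of the six breaks. It is an ancestor of their columns, and therefore of
all the $s_i$, $t_i$, and $m_i$, which lie between those columns.

The path from $z$ to $f(p_0)$ is spanned by some $(a^*,\ell,c,r)$. This follows
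from the definition of $z$ if $z\ne f(p_0)$, and from steepness otherwise. Since
$z\lhd r$, we have $m_i\lhd r$ and $m_i\wedge r\anc z\anc c$ for each $i$.

\emph{First crossing.} By~\eqref{eq:foot}, $a_1\le f(p_0)$ and
$f(p_0)\lhd t_0\preceq s_1$. As $f(p_0)\anc\ell$, also $a_1\le\ell$ and
$\ell\lhd s_1$. Lemma~\ref{lem:trap}(ii), applied to the trap of $a_1$ by $a_2$,
gives $a_2\le f(p_0)\le\ell\wedge c$. Thus Lemma~\ref{lem:cross} applies to
$a_1,a_2,a_3$ and $(a^*,\ell,c,r)$, and it yields $a_3\le r$.

Since $a_4$ traps $a_3$ and $m_3\lhd r$, Lemma~\ref{lem:trap}(i) gives $w\anc r$
with
\[
a_4\le w\le m_3 .
\]
As $a_4\not\le b_4$ and $z\anc b_4$, the vertex $w$ is not an ancestor of $z$.
Hence $z\lhd w$.

\emph{Second crossing.} Let $\ell'\prec b_4$ be a column above both $a_4$ and
$a_5$. We have $\ell'\prec b_4\prec s_5$, so Lemma~\ref{lem:trap}(ii) gives
$a_6\le\ell'\wedge s_5\le\ell'\wedge b_4$. Also $m_6\lhd w$ and
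$m_6\wedge w\anc z\anc b_4$. Thus Lemma~\ref{lem:cross} applies to $a_5,a_6,a_7$
and $(a_4,\ell',b_4,w)$, and it yields $a_7\le w$.

Since $a_7\not\le t_6$, we get $w\not\le t_6$. But $w\le m_3$ and $m_3\prec t_6$,
so $w\lhd t_6$ by~\eqref{eq:prec}. On the other hand, $z\anc t_6$ and $z\lhd w$
give $t_6\lhd w$. This is a contradiction.
\end{proof}

\section{Ordered standard examples and Kelly posets}\label{sec:kelly}

For $n\ge3$, the \emph{Kelly poset} of order $n$ consists of the following subsets
of $[n]$, ordered by inclusion: the singletons, their complements, and the proper
nonempty initial and final segments. It has a chain of size $n-1$. Let $\kappa(P)$
be the largest order of a Kelly subposet of $P$, or $2$ if there is none. We quote
three facts.

\begin{lemma}[Gorsky and Seweryn {\cite[Lemmas~11, 15, and~16]{GS}}]\label{lem:GS}
\leavevmode
\begin{enumerate}
\item Let $x$ and $y$ lie on a common face in a planar drawing of the cover graph
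of $P$. Suppose that minimal elements $a_1,\dots,a_n$ and maximal elements
$b_1,\dots,b_n$ form a standard example, with $x\le b_i$ and $a_i\le y$ for all
$i$. Then $n\le360(\kappa(P)+1)$.
\item If the cover graph of $P$ is $k$-outerplanar, then $\kappa(P)\le4k+2$.
\item Minors of $k$-outerplanar graphs are $k$-outerplanar.
\end{enumerate}
\end{lemma}

Every subgraph of a directed cover graph $G$ is the cover graph of its own
reachability order. Let $\kappa^*$ be the maximum of $\kappa$ over these orders.

\begin{proposition}\label{prop:kelly}
In every instance, $\omega\le1441\kappa^*+1442$.
\end{proposition}

\begin{proof}
Take an ordered standard example with rows $a_0,\dots,a_{n+1}$ and columns
$b_0\prec\dots\prec b_{n+1}$. Fix an out-tree $T$, and put $C_L=T[b_0]$ and
$C_R=T[b_{n+1}]$. For $i\in[n]$, let $u_i$ and $v_i$ be the first vertices in
$U[a_i]$ of $C_L$ and $C_R$, respectively. Fix dipaths $L_i$ and $R_i$ from $a_i$
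to $u_i$ and $v_i$. By~\eqref{eq:interval}, no vertex of $B\cap U[a_i]$ is below
both $b_0$ and $b_{n+1}$. So $L_i$ and $R_i$ meet $C_L\cup C_R$ only in their last
vertices. Let $\lambda_i$ and $\rho_i$ be the stubs of their last edges.

\begin{claim}\label{cl:exposed}
Let $J\subseteq[n]$. Then $|J|\le360(\kappa^*+1)$ if one of the following holds:
\begin{enumerate}
\item $b_{n+1}\lhd\rho_i$ for no $i\in J$;
\item $b_{n+1}\lhd\rho_i$ for all $i\in J$, and $v_i\not\le b_j$ for all
$i,j\in J$.
\end{enumerate}
\end{claim}

\begin{proof}
Assume that $|J|\ge2$. For $j\in J$, let $g_j$ be the last vertex of $C_R$ below
$b_j$, and take a dipath from $g_j$ to $b_j$. Its union with $C_R$ extends to an
out-tree. Since $b_j\prec b_{n+1}$, this dipath leaves $C_R$ on the left.

Let $G'$ consist of $C_R$, these dipaths, the $R_i$ with $i\in J$, and a dipath
from $a_i$ to $b_j$ avoiding $C_R$ for all $i,j\in J$ that admit one. If $i\ne j$
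and there is no such dipath, then $v_i\le g_j$, so $a_i$ still reaches $b_j$ in
$G'$. Thus the elements indexed by $J$ form a standard example in the reachability
order of $G'$. Its rows are minimal and below $b_{n+1}$. Its columns are maximal
and above $x_0$.

In case (i), no edge of $G'$ is attached to the right side of $C_R$. So $x_0$ and
$b_{n+1}$ lie on a common face. In case (ii), all the $g_j$ precede all the $v_i$
on $C_R$. Delete the edge of $C_R$ that follows the last $g_j$; none of the
comparabilities just listed is lost. A curve from $x_0$ can now follow the right
side of $C_R$, pass through the deleted edge, and follow the left side to
$b_{n+1}$. So again these two vertices lie on a common face. In both cases,
Lemma~\ref{lem:GS}(i) applies.
\end{proof}

Let $J$ be the set of all $i\in[n]$ with $\lambda_i\lhd b_0$ and
$b_{n+1}\lhd\rho_i$. By Claim~\ref{cl:exposed}(i) and its mirror image,
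$n-|J|\le720(\kappa^*+1)$. For $i\in J$, let $\Mid(i)$ be the set of $m\in J$ for
which some dipath from $a_i$ to $b_m$ avoids $C_L\cup C_R$.

\begin{claim}\label{cl:mid}
If $j,k\in J$ satisfy $u_j<u_k$ or $v_j<v_k$, then $\Mid(j)\subseteq\Mid(k)$.
\end{claim}

\begin{proof}
By symmetry, assume that $u_j<u_k$. Let $Z$ be a dipath from $a_j$ to $b_m$
avoiding $C_L\cup C_R$. Let $Z'$ be the part of $T[b_m]$ outside $C_L\cup C_R$,
and let $\beta$ be its first vertex. In the tree formed by $C_L\cup C_R$, $\beta$,
and the three stubs below, we have
$\lambda_j\lhd\lambda_k\lhd\beta\lhd\rho_k$.

Cut $L_j$, $L_k$, and $R_k$ at their stubs. The connected graphs $L_k\cup R_k$ and
$L_j\cup Z\cup Z'$ then avoid $C_L\cup C_R$, so they intersect by
Lemma~\ref{lem:sep}(ii). They do not meet on $L_j$, because $a_k\not\le u_j$. So
they meet on $Z\cup Z'$, which gives $m\in\Mid(k)$.
\end{proof}

For $i\in J$, let $\gap(i)=\{m\in J: u_i\not\le b_m\text{ and }v_i\not\le b_m\}$.
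By~\eqref{eq:interval}, this is an interval of $J$ containing $i$. The columns
before it are above $u_i$, and the columns after it are above $v_i$. Clearly
$\gap(i)\setminus\{i\}\subseteq\Mid(i)$. Call $i$ \emph{wide} if
$\gap(i)\ne\{i\}$.

We show that if $i$ is wide, then $\gap(i)$ meets $\gap(j)$ for every $j\in J$.
Otherwise, by symmetry, $\gap(i)$ lies entirely before $\gap(j)$. Pick
$k\in\gap(i)\setminus\{i\}$. From $v_i\le b_j$ we get $v_i<v_j$, and from
$u_j\le b_k$ we get $u_j<u_k$. Claim~\ref{cl:mid} now gives
$k\in\Mid(i)\subseteq\Mid(j)\subseteq\Mid(k)$, contrary to $a_k\not\le b_k$.

So the gaps of the wide indices, if there are any, have a common element $m$. The
wide indices $i\le m$ satisfy Claim~\ref{cl:exposed}(ii), and the others satisfy
its mirror image. Hence at most $720(\kappa^*+1)$ indices are wide.

Finally, renumber the indices of $J$ that are not wide as $1,\dots,q$, keeping
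their order, and suppose that $q\ge3$. For $i<j$ we have $v_i\le b_j$ and
$u_j\le b_i$, and hence $v_i<v_j$ and $u_j<u_i$. Define a map $\varphi$ on the
Kelly poset of order $q$. It sends $\{i\}$ to $a_i$ and $[q]\setminus\{i\}$ to
$b_i$. For $2\le i\le q-2$, it sends $[i]$ to $v_i$ and $[q]\setminus[i]$ to
$u_{i+1}$. This map preserves order. Conversely, if $\varphi(X)\le\varphi(Y)$ and
$i\in X\setminus Y$, then $a_i\le\varphi(X)\le\varphi(Y)\le b_i$, which is false.
So $\varphi$ is an embedding, and $q\le\kappa^*$.

Altogether, $n+2\le1440(\kappa^*+1)+\kappa^*+2$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

Let $P$ have a planar cover graph, and let $I\subseteq\Inc(P)$. Apply
Lemma~\ref{lem:unfold}, draw the resulting cover graph with $x_0$ on the exterior
face, and apply Proposition~\ref{prop:reduce}. We obtain an ordered instance
$(P',y,I')$ with the following properties.
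\begin{itemize}[noitemsep]
\item The cover graph of $P'$ is a minor of that of $P$.
\item Apart from at most one element, $P'$ is a subposet of $P$ or of $P^{-1}$,
and correspondingly $I'\subseteq I$ or $I'\subseteq I^{-1}$.
\end{itemize}
Let $\omega$ and $\kappa^*$ refer to this instance. By Theorem~\ref{thm:ordered},
\begin{equation}\label{eq:final}
\dim_P(I)\le2\bigl(2(722\,\omega+2)+2\bigr)=2888\,\omega+12.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:se}]
Let $Q$ be a subposet of a poset $P$ with a planar cover graph, and take
$I=\Inc(Q)$. An ordered standard example uses only rows and columns of $I'$, which
are elements of $Q$. Standard examples are self-dual, so $\omega\le\se(Q)$.
Now~\eqref{eq:final} gives $\dim(Q)=\dim_P(I)\le2888\se(Q)+12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Take $I=\Inc(P)$. By~\eqref{eq:final} and Proposition~\ref{prop:kelly},
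$\dim(P)=\Oh(\kappa^*)$. If $P$ has height $h$, then every dipath in the cover
graph of $P'$ has at most $h+1$ vertices, so $\kappa^*\le h+2$. If the cover graph
of $P$ is $k$-outerplanar, then $\kappa^*\le4k+2$ by Lemma~\ref{lem:GS}(ii)
and~(iii).
\end{proof}

For the algorithm mentioned in the introduction, note that
Sections~\ref{sec:traps}--\ref{sec:key} use~\eqref{eq:prec} only in the leftmost
out-tree and in its mirror counterpart. So $\prec$ may be defined using just these
two trees. Shadows, links, breaks, and spanned paths can then all be listed in
polynomial time. Instead of selecting one instance in each of the two reductions,
the algorithm colors all the instances that arise.

\end{document}
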